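\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}

\title{A note on sub-Burgess bounds in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a prime, and let $f$ be a holomorphic newform of fixed weight and
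level $M^2$ whose nebentypus is defined modulo $M$. If the nebentypus is
trivial and $\theta$ is a suitable fixed form with complex multiplication, we
prove that
\begin{align*}
L\left(\tfrac12,f\times\theta\right)\ll M^{3/4-1/32+\eps}.
\end{align*}
For any such nebentypus we prove that
\begin{align*}
L\left(\tfrac12,f\right)\ll M^{3/8-1/64+\eps}.
\end{align*}
Both exponents are smaller than the Burgess exponent. The bounds hold for every
$f$, including the supercuspidal ones, provided that $M$ avoids a set of primes
with $O(x^\eps)$ elements up to $x$.
\end{abstract}

\maketitle

\section{Introduction}

The Burgess bound for an $L$-function of conductor $\mathfrak q$ is
$\mathfrak q^{3/16+\eps}$. Burgess \cite{Bu} proved it for Dirichlet
$L$-functions. For the twists $g\otimes\chi$ of a fixed cusp form by a character
of prime modulus $M$, it reads $L(\frac12,g\otimes\chi)\ll M^{3/8+\eps}$. This is
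due to Bykovskii \cite{By} and Blomer and Harcos \cite{BH}. Munshi \cite{Mu}
arrived at the same exponent with his $GL(2)$ delta method, and pointed to the
problem of improving it. Cubic moments give the Weyl exponent $1/6$ in place of
$3/16$ for Dirichlet $L$-functions and for certain self-dual forms, by the work
of Conrey and Iwaniec \cite{CI}, Petrow and Young \cite{PY}, and Hu, Petrow and
Young \cite{HPY}. That method needs a degree two central value to be
non-negative, and so it needs a trivial central character.

The twist $g\otimes\chi$ is a very special newform of level $M^2$. In this note
we consider the whole family to which it belongs. Fix $k\geq1$. Let
$\mathcal F_k(M)$ be the set of holomorphic cuspidal newforms of weight $k$ and
level $M^2$ whose nebentypus has conductor $1$ or $M$. The twists of level one
forms make up a negligible part of this set. It also contains twists of newforms
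of level $M$, and forms that are supercuspidal at $M$ and are not twists of any
form of smaller level. We go below the Burgess exponent for two $L$-functions
attached to $f\in\mathcal F_k(M)$, of degrees four and two. In both theorems
$\mathcal X_k$ is a set of primes, depending only on $k$, such that
\begin{align}\label{sparse}
\#\{M\in\mathcal X_k:M\leq x\}\ll_{k,\eps}x^\eps .
\end{align}

\begin{theorem}\label{thm1}
Let $k$ be even. Let $\theta$ be the theta series of an unramified Hecke
character of an imaginary quadratic field, and suppose that its weight is odd
and larger than $k$. Suppose $M\notin\mathcal X_k$ is prime and
$f\in\mathcal F_k(M)$ has trivial nebentypus. Then
\begin{align*}
L\left(\tfrac12,f\times\theta\right)\ll_{k,\theta,\eps}M^{3/4-1/32+\eps}.
\end{align*}
\end{theorem}

Here the conductor has size $M^4$. The convexity bound is $M^{1+\eps}$ and the
Burgess bound would be $M^{3/4+\eps}$. (If the weight of $\theta$ is odd and
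smaller than $k$, the root number is $-1$ for large $M$.) Subconvexity for
Rankin--Selberg $L$-functions in the level aspect goes back to Kowalski, Michel
and VanderKam \cite{KMV}, who saved the power $1/80$ of the level. The general
case is due to Michel and Venkatesh \cite{MV}; see Humphries and Yang \cite{HY}
for recent progress. We know of no bound in the literature that reaches the
Burgess exponent in the setting of Theorem~\ref{thm1}.

\begin{theorem}\label{thm2}
Suppose $M\notin\mathcal X_k$ is prime and $f\in\mathcal F_k(M)$. Then
\begin{align*}
L\left(\tfrac12,f\right)\ll_{k,\eps}M^{3/8-1/64+\eps}.
\end{align*}
\end{theorem}

The interest lies in non-trivial nebentypus, where cubic moments do not apply.
The uniform bound of Yang \cite{Ya} gives $M^{31/64+\eps}$. For twists of
newforms of level $M$ and trivial nebentypus, Sun and Wang \cite{SW} obtained
$M^{5/12+\eps}$. The case $k=1$ of Theorem~\ref{thm2} concerns odd irreducible
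two dimensional Artin representations that are tamely ramified and have
conductor $M^2$.

The exceptional set enters at one point only. Nobody knows how to exclude that
the normalized Hecke eigenvalues $\lambda_f(p)$ are tiny for nearly all $p$ up
to a small power of the level. To be precise, let $Y$ and $U$ be the largest
powers of $2$ not exceeding $M^{1/4}$ and $M^{1/32}$ respectively. Let $\cP_Z$
be the set of primes in $(Z,2Z]$, and put
\begin{align*}
\Lambda_f(Z)=\frac1{|\cP_Z|}\sum_{p\in\cP_Z}|\lambda_f(p)|^2,\qquad
\Lambda_f=\Lambda_f(Y)\Lambda_f(U).
\end{align*}

\begin{theorem}\label{thm3}
For every sufficiently large prime $M$, the bounds of Theorems~\ref{thm1}
and~\ref{thm2} hold with the left hand sides multiplied by $\Lambda_f^2$ and
$\Lambda_f$ respectively.
\end{theorem}

We define $\mathcal X_k$ to be the set of primes $M$ such that
$\min\{\Lambda_f(Y),\Lambda_f(U)\}<1/2$ for some $f\in\mathcal F_k(M)$. Then the
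first two theorems follow from Theorem~\ref{thm3} and \eqref{sparse}. For twists
of a fixed form we have $\Lambda_f\to1$, so these forms need no exceptional set.

These results fall short of what one would like in two respects. We do not reach
the Weyl exponents $2/3$ and $1/3$. We also cannot show that $\mathcal X_k$ is
finite, although the Riemann Hypothesis for adjoint $L$-functions implies this.

We use the amplified pre-trace inequality of Iwaniec and Sarnak \cite{IS}.
Following Hu and Saha \cite{HS}, the test function at $M$ is a matrix
coefficient. As in the work of Fouvry, Kowalski and Michel \cite{FKM1}, square
root cancellation in a complete sum then leads to the Burgess exponent. To go
further we find cancellation between different matrices. This step combines the
shifting argument of Burgess with a bound for an operator norm by the trace of a
power. The latter device has recently been used in other problems by Guth and
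Maynard \cite{GM} and by Blomer and Pascadi \cite{BP}. The complete sums are
estimated with Katz's theory of hypergeometric sheaves \cite{Ka}, in the manner
of \cite{FKM2}. The bound \eqref{sparse} comes from Linnik's argument, as
extended by Duke and Kowalski \cite{DK}.

\section{Idea of the proof}

In this sketch we ignore factors $M^\eps$ and take $\Lambda_f\asymp1$. Both
central values are given by periods over a fixed torus. So it suffices to bound
the value of a suitable unit vector $\phi$ in the automorphic representation of
$f$ at points of this torus. For the diagonal torus, an amplifier of length $L$
gives roughly
\begin{align*}
|\phi|^2\ll\frac ML+\frac{M^{1/2}}{L^3}
\Bigl|\sum_{a,b,c,d\sim L}\alpha(ad-bc)\,\omega(d)\,
H\Bigl(\frac{ad}{ad-bc}\Bigr)\Bigr|.
\end{align*}
Here $\alpha$ comes from the square of the amplifier, $\omega$ is a character,
and $H$ is a bounded hypergeometric function on $\F_M$. The trivial estimate is
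$M/L+M^{1/2}L$, which gives the Burgess exponent when $L=M^{1/4}$.

Put $m=ad$ and $n=bc$. We shall treat the resulting coefficients in $m$ and $n$
as arbitrary, and for this reason the choice of torus will not matter. We take
the amplifier to be a product of two factors. Then the determinant splits as
$m-n=hr$, with $h\sim Y$ and $r\sim L^2/Y$, where $Y\leq L$ is at our disposal.
For given $r$ we cut $m$ and $n$ into short progressions $m=m_0+ri$ and
$n=m_0+rj$, with $i,j\ll Y$. The argument of $H$ becomes
\begin{align*}
\frac{m}{m-n}=\frac{t+i}{i-j},\qquad t\equiv m_0/r\pmod M.
\end{align*}
So each piece is a bilinear form whose matrix $B_t$ depends on the single
parameter $t\in\F_M$. Since we allow the progressions to overlap, $t$ takes
about $L^4/Y$ values. This is well above $M^{1/2}$, and we can afford to extend
the sum to all $t$.

By Deligne's theorem the sum of $\tr(B_tB_t^*)^3$ over $t\in\F_M$ is
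$O(MY^4+M^{1/2}Y^6)$. We take $Y=M^{1/4}$. H\"older's inequality then saves
$L^{2/3}M^{-1/8}$ over the trivial estimate, and we get
\begin{align*}
|\phi|^2\ll M/L+M^{5/8}L^{1/3}.
\end{align*}
The best choice is $L=M^{9/32}$, which gives $|\phi|^2\ll M^{23/32}$.

\section{The set up}\label{setup}

We treat the two $L$-functions together. For Theorem~\ref{thm1} let $K$ be the
imaginary quadratic field attached to $\theta$, and $\cO$ its ring of integers.
For Theorem~\ref{thm2} let $K=\Q\times\Q$ and $\cO=\Z\times\Z$. We write
$x\mapsto\bar x$, $N$ and $\Tr$ for the involution, norm and trace of any
quadratic algebra. Implied constants may depend on $k$, $\theta$ and $\eps$, and
$M$ is large.

We regard $G=GL(2)$ as the group of $\Q$-linear automorphisms of $K$, with the
integral structure given by $\cO$. Every endomorphism of $K$ can be written
uniquely as
\begin{align}\label{coord}
\gamma=[u,w]:x\mapsto ux+w\bar x,\qquad\text{with}\quad
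\tr\gamma=\Tr u,\quad\det\gamma=Nu-Nw .
\end{align}
If $K=\Q\times\Q$ and
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then
$u=(a,d)$ and $w=(b,c)$. We use the same notation for $A=\cO/M\cO$, which is
either $\F_M\times\F_M$ or $\F_{M^2}$.

Let $\pi$ be the unitary automorphic representation attached to $f$. Let
$\omega$ be the restriction of the central character of $\pi_M$ to
$\Z_M^\times$, viewed as a character of $\F_M^\times$. Since
$f\in\mathcal F_k(M)$, the representation $\pi_M$ is a principal series induced
from two characters of conductor $M$, or a Steinberg representation twisted by a
character of conductor $M$, or a supercuspidal representation of depth zero. The
group $G(\F_M)$ acts on the vectors of $\pi_M$ fixed by the principal congruence
subgroup of level $M$. This space has exactly one irreducible constituent $\rho$
of dimension larger than one, and $\dim\rho\leq M+1$.

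The representation $\rho$ corresponds to a quadratic algebra $E$ over $\F_M$ and
a character $\Theta$ of $E^\times$ which restricts to $\omega$ on
$\F_M^\times$. Either $E=\F_M\times\F_M$ and $\Theta=(\chi_1,\chi_2)$ with both
$\chi_i\neq1$, or $E=\F_{M^2}$ and $\Theta\neq\Theta^M$. By the character table
of $G(\F_M)$, for non-scalar $\gamma$ we have
\begin{align}\label{char}
\tr\rho(\gamma)=\pm\sum_{\substack{z\in E^\times\\ \Tr z=\tr\gamma,\ Nz=\det\gamma}}
\Theta(z)\;-\;\delta\,\chi_1(\det\gamma).
\end{align}
The sign depends only on $E$. The last term is present, with $\delta=1$, only if
$E$ is split and $\chi_1=\chi_2$.

Define a character $\Omega$ of $A^\times$ by $\Omega(a,d)=\omega(d)$ if $A$ is
split, and by $\Omega=1$ otherwise. The second case occurs only in
Theorem~\ref{thm1}, where $\omega=1$. Thus $\Omega$ always restricts to $\omega$
on $\F_M^\times$. Note that
\begin{align}\label{notnorm}
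\Omega\neq\eta\circ N\qquad\text{for every character $\eta\neq1$ of $\F_M^\times$.}
\end{align}
Averaging $\bar\Omega\tr\rho$ over $A^\times$ shows that the $\Omega$-eigenspace
of $A^\times$ in $\rho$ is one dimensional. Let $\xi$ be a unit vector in it.

If $A$ is split, $\xi$ is proportional to the translate of the newvector by
$\operatorname{diag}(M,1)$. Indeed, this translate is an $\Omega$-eigenvector
for the matrices that are diagonal modulo $M$, and it lies in $\rho$ by
\eqref{notnorm}. In the Kirillov model it is supported on $M^{-1}\Z_M^\times$.

Let $\phi=\otimes\phi_v\in\pi$, where $\phi_M$ is a multiple of $\xi$, the other
finite components are spherical, and $\phi_\infty$ has a fixed $SO(2)$-weight.
We evaluate $\phi$ at the following points $g\in\A_K^\times\subset G(\A)$.
\begin{itemize}
\item If $K$ is a field, $g$ belongs to a fixed set of finite ideles
representing the ideal classes. We choose these with almost all components equal
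to $1$, so that $g_M=1$. We put $y=1$.
\item If $K=\Q\times\Q$, then $g_\infty=\operatorname{diag}(y,1)$ with
$1\leq y\leq M^{1/2}$, and the finite components of $g$ are $1$.
\end{itemize}
Norms are taken in $L^2(G(\Q)\R_+\backslash G(\A))$, for a fixed Haar measure
which gives each $G(\Z_p)$ volume one.

\begin{proposition}\label{value}
At these points we have $\Lambda_f\,|\phi(g)|\ll M^{23/64+\eps}\|\phi\|$.
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm3}]
We use Deligne's bound $|\lambda_f(n)|\leq d(n)$ (due to Deligne and Serre if
$k=1$) and the standard estimate $L(1,\Ad\pi)\ll M^\eps$.

First let $K=\Q\times\Q$. Take for $\phi$ the adelic lift of $f$, translated by
$\operatorname{diag}(M,1)$ at the place $M$. The Rankin--Selberg method gives
$\|\phi\|^2\asymp L(1,\Ad\pi)$, and
\begin{align*}
F(y):=\phi(\operatorname{diag}(y,1))=
\sum_{n\geq1}\frac{\lambda_f(n)}{\sqrt n}\Bigl(\frac{ny}M\Bigr)^{k/2}e^{-2\pi ny/M}.
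\end{align*}
Hence
\begin{align*}
\int_0^\infty F(y)\,\frac{dy}y=(2\pi)^{-k/2}\,\Gamma(k/2)\,L\left(\tfrac12,f\right).
\end{align*}
The Fricke involution gives $|F(1/y)|=|F(y)|$. The range $y\geq M^{1/2}$
contributes $O(M^{1/4+\eps})$ trivially. Proposition~\ref{value} covers
$1\leq y\leq M^{1/2}$. This gives
$\Lambda_fL(\frac12,f)\ll M^{23/64+\eps}$.

Now let $K$ be a field. Let $\Xi$ be the unitary Hecke character giving
$\theta$, and let $\kappa+1$ be the weight of $\theta$. Since $\kappa$ is even,
$\Xi$ is trivial on $\A^\times$. Since $\kappa\geq k$, we can choose
$\phi_\infty$ so that $K_\infty^\times$ acts on it by $\Xi_\infty^{-1}$. Let $S$
consist of $\infty$, $M$ and the primes ramified in $K$. Waldspurger's formula
\cite{Wa} says that
\begin{align*}
\frac1{\|\phi\|^2}\Bigl|\int_{K^\times\A^\times\backslash\A_K^\times}
\phi(t)\Xi(t)\,dt\Bigr|^2\asymp
\frac{L^S(\frac12,f\times\theta)}{L^S(1,\Ad\pi)}\prod_{v\in S}I_v,
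\end{align*}
where $L^S$ omits the factors in $S$, and
\begin{align*}
I_v=\int_{K_v^\times/\Q_v^\times}
\frac{\langle\pi_v(t)\phi_v,\phi_v\rangle}{\langle\phi_v,\phi_v\rangle}\,\Xi_v(t)\,dt .
\end{align*}
At finite places the image of the units has volume one.

The integrand of $I_\infty$ is identically one. We have $I_M=1$: the integrand
is one on the units, and if $M$ splits it vanishes off the image of the units,
because of the support of $\xi$ in the Kirillov model. If $p=\mathfrak p^2$ is
ramified, then
\begin{align*}
I_p=1+\Xi(\mathfrak p)\lambda_f(p)\frac{\sqrt p}{p+1}\geq\frac{(\sqrt p-1)^2}{p+1}.
\end{align*}
The omitted Euler factors are of size one, as $\pi$ is tempered. Finally,
$\phi(t)\Xi(t)$ depends only on the ideal class of $t$. So
Proposition~\ref{value} gives
$\Lambda_f^2L(\frac12,f\times\theta)\ll M^{23/32+\eps}$.
\end{proof}

\section{Computing the matrix coefficient}

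For $\gamma\in G(\F_M)$ put $\Phi(\gamma)=\langle\rho(\gamma)\xi,\xi\rangle$.
Write $e_M(x)=e^{2\pi ix/M}$. For $x\in\F_M-\{0,1\}$ define
\begin{align*}
H(x)=M^{-3/2}\sum_{\substack{t\in A^\times,\ z\in E^\times\\ Nt=xNz}}
\bar\Omega(t)\Theta(z)\,e_M(\Tr t-\Tr z),
\end{align*}
and set $H(0)=H(1)=0$.

\begin{lemma}\label{coef}
Let $\gamma=[u,w]\in G(\F_M)$, with $u,w\in A$.
\begin{enumerate}
\item If $Nu\,Nw\neq0$, then
$\Phi(\gamma)=c_MM^{-1/2}\,\Omega(u)H(Nu/\det\gamma)$, where $c_M\ll1$ does not
depend on $\gamma$.
\item If $w\neq0$ and $Nw=0$, then $\Phi(\gamma)\ll M^{-1}$.
\item If $u\neq0$ and $Nu=0$, then $\Phi(\gamma)\ll M^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell=\det\gamma$. The orthogonal projection onto $\xi$ is the average of
$\bar\Omega(t)\rho(t)$ over $t\in A^\times$. Hence $\Phi(\gamma)$ is the average
of $\bar\Omega(t)\tr\rho(t\gamma)$. In all three cases $w\neq0$, so $t\gamma$ is
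never scalar. The last term of \eqref{char} averages to zero by \eqref{notnorm}.
Thus
\begin{align}\label{phi1}
\Phi(\gamma)=\frac{\pm1}{|A^\times|}
\sum_{\substack{\ell Nt=Nz\\ \Tr(tu)=\Tr z}}\bar\Omega(t)\Theta(z).
\end{align}
We detect the condition on the traces by the characters $e_M(s\,\cdot)$,
$s\in\F_M$. The term $s=0$ vanishes unless $\Omega=\eta\circ N$ and
$\Theta=\eta\circ N$ for the same $\eta$. This is impossible, by \eqref{notnorm}
and because $\Theta\neq1$. The terms with $s\neq0$ are all equal, as one sees on
dividing $t$ and $z$ by $s$. Therefore
\begin{align}\label{phi2}
\Phi(\gamma)=\pm\frac{M-1}{M|A^\times|}\sum_{\ell Nt=Nz}
\bar\Omega(t)\Theta(z)\,e_M(\Tr(tu)-\Tr z).
\end{align}
Replacing $t$ by $t/u$ gives (1).

In the other two cases $A$ is split. In case (2) we have $Nu=\ell$. After $t$ is
replaced by $t/u$, the sum in \eqref{phi1} runs over pairs $t,z$ with the same
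trace and norm, up to the factor $\Omega(u)$. If $E$ is a field, this forces
$t=z\in\F_M^\times$, and the sum is $M-1$. If $E$ is split, then $z=t$ or
$z=\bar t$. Both complete sums vanish since $\chi_1,\chi_2\neq1$. The scalars
have been counted twice, so the sum is $-(M-1)$. This gives (2).

In case (3) only one coordinate of $t$ occurs in $\Tr(tu)$. We eliminate the
other one using $\ell Nt=Nz$. The sum in \eqref{phi2} becomes a product of Gauss
sums over $\F_M^\times$ and $E^\times$, and has modulus at most $M^{3/2}$.
\end{proof}

For distinct $i,j\in\F_M$ put $H_{i,j}(t)=H((t+i)/(i-j))$.

\begin{lemma}\label{products}
We have $|H(x)|\leq2$. Moreover, let $(i_1,j_1),\dots,(i_6,j_6)$ be pairs of
distinct elements of $\F_M$. Suppose that one of the sets $\{i_s,j_s\}$ occurs
exactly once among these six sets. Then
\begin{align*}
\sum_{t\in\F_M}\prod_{s=1}^3H_{i_s,j_s}(t)\prod_{s=4}^6\overline{H_{i_s,j_s}(t)}
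\ll M^{1/2},
\end{align*}
with an absolute implied constant.
\end{lemma}

\begin{proof}
Regard $A^\times\times E^\times$ as a four dimensional torus over $\F_M$. The
summand in the definition of $H$ is the trace function of a rank one sheaf on
it. Consider the direct image of this sheaf, with compact supports, under
$(t,z)\mapsto Nt/Nz$.

Over $\F_{M^2}$ the torus splits. There $\Omega$ becomes the pair of characters
$(1,\omega')$, with $\omega'=\omega\circ N$. Also $\Theta$ becomes a pair
$(\Theta_1,\Theta_2)$ of non-trivial characters with
$\Theta_1\Theta_2=\omega'$. The direct image becomes, up to a shift, Katz's
hypergeometric complex with parameters
$(1,\bar\omega';\bar\Theta_1,\bar\Theta_2)$. The two pairs are disjoint and have
the same product. By \cite[Theorem~8.4.2]{Ka} the direct image is therefore a
single sheaf $\cH$, placed in degree three, with the following properties.
\begin{itemize}
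\item On $\mathbb P^1-\{0,1,\infty\}$ it is lisse of rank two, geometrically
irreducible and pure of weight three. It is everywhere tame.
\item Its local monodromy at $1$ is a pseudo-reflection of determinant one, that
is, a non-trivial unipotent element.
\item Its local monodromy at $0$ has one Jordan block for each distinct
character in the first pair. In particular it is not scalar.
\end{itemize}
We twist $\cH$ so that it has weight zero. Its trace function on $\F_M-\{0,1\}$
is then $-H$, and that of its dual is $-\bar H$. In particular $|H|\leq2$. The
geometric monodromy group of $\cH$ is irreducible and contains a non-trivial
unipotent element. Hence it contains $SL(2)$.

Let $\cH_{i,j}$ be the pull-back of $\cH$ by $t\mapsto(t+i)/(i-j)$. The points of
the affine line at which its local monodromy is not scalar are exactly $-i$ and
$-j$. So if $\{i,j\}\neq\{i',j'\}$, then $\cH_{i,j}$ is not geometrically
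isomorphic to a rank one twist of $\cH_{i',j'}$ or of its dual.

Our sum involves six sheaves, each an $\cH_{i,j}$ or its dual. Choose one
representative from each of their classes under rank one twists. (In rank two
the dual is itself a twist.) By the Goursat--Kolchin--Ribet criterion
\cite[Proposition~1.8.2]{Ka}, the geometric monodromy group of the direct sum of
the six sheaves contains a product of copies of $SL(2)$, one for each class.
Each copy acts by the standard representation on the sheaves of its class and
trivially on the others. By hypothesis some class contains only one of the six
sheaves. The corresponding $SL(2)$ has no coinvariants on the tensor product.

It follows that $H^2_c$ of the tensor product vanishes, on the affine line with
the points $-i_s,-j_s$ removed. The tensor product is tame, so the dimension of
$H^1_c$ is bounded by the Euler--Poincar\'e formula. Deligne's theorem
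\cite{De} gives the result. The removed points contribute zero to our sum.
\end{proof}

\section{Applying the pre-trace inequality}\label{pretrace}

Put $L=YU\asymp M^{9/32}$. For a compactly supported continuous function $h$ on
$G(\A)/\R_+$, let $R(h)$ be the corresponding convolution operator, and put
$h^*(x)=\overline{h(x^{-1})}$. Cauchy's inequality applied to the kernel of
$R(h)$ gives
\begin{align}\label{cs}
|R(h)\phi(g)|^2\leq\|\phi\|^2\sum_{\gamma\in G(\Q)}(h*h^*)(g^{-1}\gamma g).
\end{align}

We choose $h$ as follows. At infinity we fix a smooth compactly supported
function $h_\infty$ on $G(\R)/\R_+$, supported on positive determinants, such
that $\pi_\infty(h_\infty)\phi_\infty=\phi_\infty$. This is possible since the
weight spaces are one dimensional. Put $W=h_\infty*h_\infty^*$. At $M$ we take
$h_M=\dim\rho\cdot\overline\Phi$ on $G(\Z_M)$, and zero elsewhere. By Schur
orthogonality $\pi_M(h_M)\xi=\xi$ and $h_M*h_M^*=h_M$.

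At the other places we use Hecke operators. For $(\ell,M)=1$, let $T_\ell$ be
$\ell^{-1/2}$ times the characteristic function of the integral matrices whose
determinant is $\ell$ times a unit. The eigenvalue of $T_p$ on $\phi$ has
modulus $|\lambda_f(p)|$. Let $x_p$ be its complex conjugate, so $|x_p|\leq2$.
Our amplifier is $\mathcal A_Y\mathcal A_U$, where
$\mathcal A_Z=\sum_{p\in\cP_Z}x_pT_p$. Then $R(h)\phi=S_YS_U\phi$, where
\begin{align}\label{lower}
S_Z=\sum_{p\in\cP_Z}|x_p|^2\ll Z,\qquad S_YS_U\gg\Lambda_fL(\log M)^{-2}.
\end{align}

The operator $R(h)$ factors through the space of functions with the same central
character as $\phi$. On that space $T_p^*=\epsilon_pT_p$ and
$T_p^2=T_{p^2}+\bar\epsilon_p$, with $|\epsilon_p|=1$. So
\begin{align*}
\mathcal A_Z\mathcal A_Z^*=S_Z+\sum_\ell c_Z(\ell)T_\ell,\qquad
c_Z(\ell)=\sum_{\substack{p,p'\in\cP_Z\\ pp'=\ell}}x_p\bar x_{p'}\epsilon_{p'}.
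\end{align*}
The sets $\cP_Y$ and $\cP_U$ are disjoint. So the amplifier times its adjoint is
$\sum_\ell c(\ell)T_\ell$, where $c$ is the Dirichlet convolution
$(S_Y\delta_1+c_Y)*(S_U\delta_1+c_U)$. This sequence is supported on
$\ell\leq16L^2$, and
\begin{align}\label{cbounds}
\sum_\ell|c(\ell)|\ell^{-1/2}\ll L,\qquad\sum_\ell|c(\ell)|\ll L^2 .
\end{align}

Let $\mathfrak a\subset K$ be the fractional ideal generated by the finite part
of $g$. The sum in \eqref{cs} equals $\dim\rho\cdot\mathcal S$, where
\begin{align*}
\mathcal S=\sum_\ell\frac{c(\ell)}{\sqrt\ell}
\sum_{\substack{\gamma\in\End_\Z(\mathfrak a)\\ \det\gamma=\ell}}
\overline{\Phi(\gamma)}\,W(g_\infty^{-1}\gamma g_\infty).
\end{align*}
We shall prove that
\begin{align}\label{goal}
\mathcal S\ll LM^\eps .
\end{align}
By \eqref{cs} and \eqref{lower} this gives
$\Lambda_f^2|\phi(g)|^2\ll M^{1+\eps}L^{-1}\|\phi\|^2$, which is
Proposition~\ref{value}.

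There is a fixed integer $C\geq1$ such that, in the coordinates \eqref{coord},
\begin{align*}
C\cO\times C\cO\subset\End_\Z(\mathfrak a)\subset C^{-1}\cO\times C^{-1}\cO .
\end{align*}
We take $C=1$ if $K=\Q\times\Q$. For $\gamma=[u,w]$ put $m=C^2Nu$ and $n=C^2Nw$.
These are integers with $m-n=C^2\ell$.

On the support of $W$ the entries of $g_\infty^{-1}\gamma g_\infty$ are
$O(\sqrt\ell)$. Hence $m,n\ll\ell$. The coordinates of $u$ are $O(\sqrt\ell)$,
and those of $w$ are $O(y\sqrt\ell)$. All these quantities are $o(M)$. So each
of $u,w,m,n$ vanishes modulo $M$ only if it is zero. By the divisor bound, a
non-zero value of $m$ comes from $O(M^\eps)$ values of $u$, and the same is true
of $n$ and $w$.

\section{Treating the degenerate terms}

We first estimate the terms of $\mathcal S$ with $mn=0$. For each $\ell$ there
are $O(M^\eps)$ matrices with $u=0$ or $w=0$. Since $|\Phi|\leq1$, they
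contribute $O(LM^\eps)$ by \eqref{cbounds}.

The other terms with $mn=0$ occur only if $K=\Q\times\Q$. There are
$O(y\sqrt\ell M^\eps)$ matrices with $n=0$ and $w\neq0$. There are
$O(\sqrt\ell M^\eps)$ matrices with $m=0$ and $u\neq0$. By parts (2) and (3) of
Lemma~\ref{coef}, they contribute
\begin{align*}
\ll M^\eps\Bigl(\frac yM+\frac1{M^{1/2}}\Bigr)\sum_\ell|c(\ell)|
\ll L^2M^{-1/2+\eps}\ll L .
\end{align*}

For each $\ell$ there are $O(\ell M^\eps)$ matrices with $mn\neq0$, and for these
$\Phi(\gamma)\ll M^{-1/2}$. We use this trivial estimate for three of the four
terms in
\begin{align*}
c=S_YS_U\delta_1+S_Yc_U+S_Uc_Y+c_Y*c_U .
\end{align*}
The first three contribute
\begin{align*}
\ll M^{-1/2+\eps}(YU+YU^3+UY^3)\ll LM^\eps,
\end{align*}
because $U\leq Y\leq M^{1/4}$. It remains to bound the part $\mathcal S^\star$ of
$\mathcal S$ in which $mn\neq0$ and $c$ is replaced by $c_Y*c_U$.

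In $\mathcal S^\star$ we have $L^2\leq\ell\leq16L^2$. So $\ell=pr_0$, where
$p\in\cP_Y$, and $r_0\asymp YU^2$ is the product of the other three primes. The
coefficient splits accordingly into a bounded function of $p$ times a bounded
function of $r_0$. Put $r=C^2r_0$ and $R=8C^2YU^2$, so that $r\leq R$ and
$m-n=pr$. We may impose $|m|,|n|\leq X$, where $X\geq RY$ is a suitable constant
multiple of $L^2$.

Next we separate $u$ from $w$. We split $\End_\Z(\mathfrak a)$ into $O(1)$
cosets of $C\cO\times C\cO$. Fix $V\in C_c^\infty(0,\infty)$ equal to one on
$[1,16]$, and put $W_0(x)=W(x)V(\det x)$. This is a fixed smooth compactly
supported function on the space of real $2\times2$ matrices, and
\begin{align*}
W(g_\infty^{-1}\gamma g_\infty)=W_0\bigl([u/L,\;w\bar g_\infty/(g_\infty L)]\bigr).
\end{align*}
By Fourier inversion this is an integral, of bounded total mass, of products of
a unimodular function of $u$ and a unimodular function of $w$. We insert
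Lemma~\ref{coef}(1), and collect the $u$ with a given $m$ and the $w$ with a
given $n$. After a complex conjugation we obtain
\begin{align}\label{reduce}
\mathcal S^\star\ll\frac{M^\eps}{M^{1/2}L}\sup|\mathcal T|,
\end{align}
where
\begin{align}\label{T}
\mathcal T=\sum_{1\leq h\leq2Y}\ \sum_{1\leq r\leq R}\alpha_1(h)\alpha_2(r)
\sum_{\substack{|m|,|n|\leq X\\ m-n=hr}}\beta_1(m)\beta_2(n)\,
H\Bigl(\frac m{m-n}\Bigr).
\end{align}
The supremum is over all sequences $\alpha_1,\alpha_2,\beta_1,\beta_2$ bounded
by one. We extend them by zero outside the indicated ranges.

\section{Applying H\"older's inequality followed by the trace method}

\begin{proposition}\label{key}
Let $Y,R\geq1$ be integers. Suppose that $X\geq RY$ and $4RX<M$. Then the sum
\eqref{T} satisfies
\begin{align*}
\mathcal T\ll M^\eps(RX)^{5/6}\bigl(MY^4+M^{1/2}Y^6\bigr)^{1/6}.
\end{align*}
\end{proposition}

\begin{proof}
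For $t\in\F_M$ define a $3Y\times Y$ matrix $B_t$ by
\begin{align*}
B_t(i,j)=\alpha_1(i-j)H_{i,j}(t),\qquad1\leq i\leq3Y,\quad1\leq j\leq Y .
\end{align*}
The entry is understood to be zero unless $1\leq i-j\leq2Y$.

Consider a term $(h,r,m,n)$ of $\mathcal T$. For each $j$ with $1\leq j\leq Y$
there is exactly one way to write $m=m_0+ri$ and $n=m_0+rj$. Namely $i=j+h$ and
$m_0=n-rj$, so that $i\leq3Y$ and $|m_0|\leq2X$. With $t\equiv m_0/r\pmod M$ we
have $m/(m-n)\equiv(t+i)/(i-j)$. Averaging over $j$ gives the identity
\begin{align*}
\mathcal T=\frac1Y\sum_{r\leq R}\alpha_2(r)\sum_{|m_0|\leq2X}\ \sum_{i,j}
\beta_1(m_0+ri)\,B_{m_0/r}(i,j)\,\beta_2(m_0+rj).
\end{align*}
The innermost sum is at most $\sqrt3\,Y\|B_{m_0/r}\|$, where $\|\cdot\|$ is the
operator norm. Let $\nu(t)$ be the number of pairs $(m_0,r)$ in these ranges
with $m_0\equiv tr\pmod M$. H\"older's inequality gives
\begin{align}\label{holder}
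\mathcal T\ll\sum_{t\in\F_M}\nu(t)\|B_t\|\leq
\Bigl(\sum_t\nu(t)\Bigr)^{2/3}\Bigl(\sum_t\nu(t)^2\Bigr)^{1/6}
\Bigl(\sum_t\|B_t\|^6\Bigr)^{1/6}.
\end{align}

The first sum on the right is $O(RX)$. The second counts the solutions of
$m_0r'\equiv m_0'r\pmod M$. As $4RX<M$, this congruence is an equality. There
are $R^2$ solutions with $m_0=0$. By the divisor bound there are $O(RXM^\eps)$
others. Since $R\leq X$, the first two factors in \eqref{holder} together are
$O((RX)^{5/6}M^\eps)$.

For the last factor we use
\begin{align*}
\|B_t\|^6\leq\tr(B_tB_t^*)^3=\sum_{\substack{i_1,i_2,i_3\\ j_1,j_2,j_3}}\
\prod_{s=1}^3B_t(i_s,j_s)\overline{B_t(i_{s+1},j_s)},\qquad i_4=i_1 .
\end{align*}
A non-zero term corresponds to a closed walk $i_1,j_1,i_2,j_2,i_3,j_3,i_1$ on
$\{1,\dots,3Y\}$ in which consecutive vertices are distinct. Note that $3Y<M$.
We regard the six edges as unordered pairs. If some edge occurs exactly once,
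the sum over $t$ is $O(M^{1/2})$ by Lemma~\ref{products}. Otherwise there are at
most three distinct edges. They form a connected graph, so the walk has at most
four distinct vertices. There are $O(Y^4)$ such walks, and each contributes
$O(M)$. Therefore
\begin{align*}
\sum_{t\in\F_M}\|B_t\|^6\ll MY^4+M^{1/2}Y^6,
\end{align*}
and the proposition follows from \eqref{holder}.
\end{proof}

In our application $Y\asymp M^{1/4}$, $R\asymp M^{5/16}$ and
$X\asymp M^{9/16}$. So $RX\asymp M^{7/8}$, and Proposition~\ref{key} gives
\begin{align*}
\mathcal T\ll M^{35/48+1/3+\eps}=M^{17/16+\eps}.
\end{align*}
From \eqref{reduce} we get
\begin{align*}
\mathcal S^\star\ll M^{17/16-1/2-9/32+\eps}=M^{9/32+\eps}.
\end{align*}
This proves \eqref{goal}, and with it Proposition~\ref{value} and
Theorem~\ref{thm3}.

\section{Counting the exceptional primes}

It remains to prove \eqref{sparse}. We use the large sieve for cuspidal
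representations in the following form; see \cite{DK}, and \cite{TZ} for an
unconditional version in every rank. There is a constant $B$ with the following
property. Let $\mathcal G$ be any set of cuspidal representations of $GL(r)$
over $\Q$, where $r\leq3$, with central characters of finite order and analytic
conductors at most $Q$. If $X\geq Q^B$ and the sequence $a_n$ is supported on
integers coprime to these conductors, then
\begin{align}\label{sieve}
\sum_{\sigma\in\mathcal G}\Bigl|\sum_{n\leq X}a_n\lambda_\sigma(n)\Bigr|^2
\ll X^{1+\eps}\sum_{n\leq X}|a_n|^2 .
\end{align}

Let $x$ be large. It suffices to count the $M\in\mathcal X_k$ with
$x<M\leq2x$. In this range $Y$ and $U$ take $O(1)$ values. So we may fix $Z$
with $x^{1/32}\ll Z\ll x^{1/4}$, and count the primes $M$ for which some
$f\in\mathcal F_k(M)$ has $\Lambda_f(Z)<1/2$.

For $p\neq M$ we have $|\lambda_f(p)|^2=1+\lambda_{\Ad\pi}(p)$. By Gelbart and
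Jacquet \cite{GJ}, $\Ad\pi$ is an isobaric sum of at most three unitary cuspidal
representations, none of which is the trivial character. These are unramified
and tempered away from $M$. They have conductor $M^{O(1)}$ and central
characters of finite order, and their archimedean components lie in a finite set
depending on $k$. One of them, say $\sigma$, satisfies
\begin{align}\label{bias}
\Bigl|\sum_{p\in\cP_Z}\lambda_\sigma(p)\Bigr|\geq\frac{|\cP_Z|}6 .
\end{align}

Only finitely many cuspidal representations with these archimedean components
are unramified at every prime. The non-trivial ones among them violate
\eqref{bias} for large $x$, by the prime number theorem for $L(s,\sigma)$, which
follows from \cite{JS}. So $\sigma$ is ramified exactly at $M$, and it
determines $M$. It is therefore enough to bound the size of the set
$\mathcal G$ of all $\sigma$ obtained in this way.

Fix an integer $J$ so large that \eqref{sieve} applies to $\mathcal G$ with
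$X=(2Z)^J$. Let $a_n$ be the characteristic function of the products of $J$
distinct primes from $\cP_Z$. These integers are coprime to all the conductors.
Since $|\lambda_\sigma(p)|\leq3$, we have
\begin{align*}
J!\sum_na_n\lambda_\sigma(n)=\Bigl(\sum_{p\in\cP_Z}\lambda_\sigma(p)\Bigr)^J
+O(|\cP_Z|^{J-1}).
\end{align*}
By \eqref{bias} and \eqref{sieve} we conclude that
\begin{align*}
|\mathcal G|\,|\cP_Z|^{2J}\ll Z^{J(1+\eps)}|\cP_Z|^J .
\end{align*}
Since $|\cP_Z|\gg Z/\log Z$ and $\eps$ is arbitrary, this gives
$|\mathcal G|\ll x^\eps$. This proves \eqref{sparse}, and completes the proofs
of Theorems~\ref{thm1} and~\ref{thm2}.

\begin{thebibliography}{99}

\bibitem{BH} V. Blomer; G. Harcos: Hybrid bounds for twisted $L$-functions.
J. reine angew. Math. \textbf{621} (2008), 53--79.

\bibitem{BP} V. Blomer; A. Pascadi: Bilinear forms with Kloosterman sums via
quadratic characters. arXiv:2607.24311

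\bibitem{Bu} D.A. Burgess: On character sums and $L$-series. II.
Proc. London Math. Soc. \textbf{13} (1963), 524--536.

\bibitem{By} V.A. Bykovskii: A trace formula for the scalar product of Hecke
series and its applications. J. Math. Sci. \textbf{89} (1998), 915--932.

\bibitem{CI} J.B. Conrey; H. Iwaniec: The cubic moment of central values of
automorphic $L$-functions. Annals of Math. \textbf{151} (2000), 1175--1216.

\bibitem{De} P. Deligne: La conjecture de Weil. II.
Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{DK} W. Duke; E. Kowalski: A problem of Linnik for elliptic curves and
mean-value estimates for automorphic representations.
Invent. Math. \textbf{139} (2000), 1--39.

\bibitem{FKM1} \'E. Fouvry; E. Kowalski; P. Michel: Algebraic twists of modular
forms and Hecke orbits. Geom. Funct. Anal. \textbf{25} (2015), 580--657.

\bibitem{FKM2} \'E. Fouvry; E. Kowalski; P. Michel: A study in sums of products.
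Phil. Trans. R. Soc. A \textbf{373} (2015), 20140309.

\bibitem{GJ} S. Gelbart; H. Jacquet: A relation between automorphic
representations of $GL(2)$ and $GL(3)$.
Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

\bibitem{GM} L. Guth; J. Maynard: New large value estimates for Dirichlet
polynomials. arXiv:2405.20552

\bibitem{HPY} Y. Hu; I. Petrow; M.P. Young: The cubic moment of $L$-functions
for specified local component families. Preprint (2025).

\bibitem{HS} Y. Hu; A. Saha: Sup-norms of eigenfunctions in the level aspect for
compact arithmetic surfaces, II: newforms and subconvexity.
Compositio Math. \textbf{156} (2020), 2368--2398.

\bibitem{HY} P. Humphries; L. Yang: Rankin--Selberg subconvexity via spectral
reciprocity. arXiv:2606.11451

\bibitem{IS} H. Iwaniec; P. Sarnak: $L^\infty$ norms of eigenfunctions of
arithmetic surfaces. Annals of Math. \textbf{141} (1995), 301--320.

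\bibitem{JS} H. Jacquet; J.A. Shalika: A non-vanishing theorem for zeta
functions of $GL_n$. Invent. Math. \textbf{38} (1976), 1--16.

\bibitem{Ka} N.M. Katz: Exponential sums and differential equations.
Annals of Math. Studies \textbf{124}, Princeton University Press, 1990.

\bibitem{KMV} E. Kowalski; P. Michel; J. VanderKam: Rankin--Selberg
$L$-functions in the level aspect. Duke Math. J. \textbf{114} (2002), 123--191.

\bibitem{MV} P. Michel; A. Venkatesh: The subconvexity problem for $GL_2$.
Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

\bibitem{Mu} R. Munshi: A note on Burgess bound. Preprint, arXiv (October 2017).

\bibitem{PY} I. Petrow; M.P. Young: The Weyl bound for Dirichlet $L$-functions
of cube-free conductor. Annals of Math. \textbf{192} (2020), 437--486.

\bibitem{SW} Q. Sun; H. Wang: A subconvex bound for twisted $L$-functions.
arXiv:2005.08185

\bibitem{TZ} J. Thorner; A. Zaman: An unconditional $GL_n$ large sieve.
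Adv. Math. \textbf{378} (2021), 107529.

\bibitem{Wa} J.-L. Waldspurger: Sur les valeurs de certaines fonctions $L$
automorphes en leur centre de sym\'etrie.
Compositio Math. \textbf{54} (1985), 173--242.

\bibitem{Ya} L. Yang: Symmetric spectral reciprocity for $GL(2)$ and uniform
subconvexity. arXiv:2607.04476

\end{thebibliography}
\end{document}
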